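# A complete criterion for $L^p$ well-posedness of constant-coefficient systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which constant-coefficient differential systems $\partial_tu=A(D)u$ are well posed in $L^p$-Sobolev spaces for $1<p<\infty$, $p\ne2$. The size, the mixed orders and the dimension are arbitrary, and pseudodifferential systems with analytic symbols are included. Well-posedness holds if and only if it holds for $p=2$ and the characteristic determinant satisfies an explicit nondegeneracy condition. In particular, the answer does not depend on $p\neq 2$. The same method characterizes the $\ell^p$-stable difference schemes in every dimension.

## 1. Introduction

Let $A(\xi)$ be an $N\times N$ matrix symbol on $\mathbb R^n$, and consider
$$\partial_tu=A(D)u,\qquad u(0)\in X_p=\prod_{j=1}^NH_p^{s_j}(\mathbb R^n).$$
We call $A$ *well posed in $X_p$* if the operators $e^{tA(D)}$, $0\le t\le1$, are uniformly bounded on $X_p$. This is equivalent to generation of a $C_0$-semigroup [DH, §2].

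### Previous results

For $p=2$ the problem is solved by the Kreiss matrix theorem [Kr]: for a family of $N\times N$ matrices $M$, the exponentials $e^{tM}$, $t\geq0$, are uniformly bounded if and only if $(\operatorname{Re}\lambda)(\lambda-M)^{-1}$ exists and is uniformly bounded for $\operatorname{Re}\lambda>0$.

For $p\ne2$, the main results are the following.

- The Schrödinger equation is ill posed (Hörmander [Hö]), and so is the wave equation for $n\ge2$ (Littman [Li]).
- A symmetric hyperbolic system is well posed exactly when its coefficient matrices commute (Brenner [B1]). This was extended to other systems whose principal symbol has imaginary spectrum [Ko, B2, GR].
- Denk and Hummel [DH] treat mixed-order pseudodifferential systems. A parabolic principal symbol is sufficient. A nonzero imaginary eigenvalue of the principal symbol on an open cone forces order one, and forces $n=1$ if that eigenvalue is radial.

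These results leave partially and degenerately damped systems undecided. The thermoelastic plate with an inertial term and Fourier's law is already such a system, and [DH] handles it by a special diagonalization. To my knowledge, no general criterion was known even for scalar differential equations in several variables, nor was it known whether the answer can depend on $p\ne2$.

### The new results

Let $\mathcal A$ be the algebra of finite sums of functions $\xi\mapsto h(\xi,1)$, where each $h$ is positively homogeneous of some real degree and real-analytic near
$$\mathbb H=\big(\mathbb R^n\times[0,\infty)\big)\setminus\{0\}.$$
It contains all complex polynomials and all real powers of $1+\mu|\xi|^2$, $\mu>0$. So it covers all differential systems and the thermoelastic systems of [DH].

Put $d=n+1$, $z=(\tau,\xi)\in\mathbb R^d$ and $O=(0,\infty)^d$.

**Definition.** A *scaling* is a family of affine maps
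$$L_rx=z_0+\sum_{j=1}^d r^{a_j}x_jv_j\qquad(r\ge1),$$
where $z_0\in\mathbb R^d$, the $v_j$ form a basis of $\mathbb R^d$, and the real exponents $a_j$ are **distinct and nonzero**. A function $f$ on $\mathbb R^d$ is *nondegenerate* if, for every scaling and all $x,x'\in O$,
$$|f(L_rx)|\asymp|f(L_rx')|\qquad(r\to\infty).$$
It is *locally nondegenerate* if this holds for the scalings with all $a_j<0$.

For a polynomial, nondegeneracy says the following. In every affine coordinate system, and for all distinct nonzero weights, the part of highest weight has no real zero off the coordinate hyperplanes.

**Theorem 1.** *Let $A$ have entries in $\mathcal A$, let $\omega\in\mathbb R$, and put*
$$P_\omega(\tau,\xi)=\det\big((\omega+i\tau)I-A(\xi)\big).$$
*Consider the estimate*
$$\sup_{t\ge0}e^{-\omega t}\|e^{tA(D)}\|_{X_p\to X_p}<\infty.\tag{$S_p$}$$
*The following are equivalent.*

1. *$(S_p)$ holds for some $p\in(1,\infty)\setminus\{2\}$.*
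2. *$(S_p)$ holds for all $p\in(1,\infty)$.*
3. *$(S_2)$ holds and $P_\omega$ is nondegenerate.*
4. *$(S_2)$ holds, and there are a constant $C$ and a finite set $\mathcal L$ of nonzero real affine functions such that $P=P_\omega$ satisfies*
$$|\partial_wP(z)|\le C|P(z)|\max_{\ell\in\mathcal L}\frac{|\partial_w\ell|}{|\ell(z)|}\tag{H}$$
*for all $w\in\mathbb R^d$ and all $z$ at which no $\ell\in\mathcal L$ vanishes.*

Thus the passage from $L^2$ to $L^p$ depends only on the characteristic polynomial. Eigenvectors and Sobolev exponents enter only through Kreiss's condition.

**Corollary 2.** *Let $p\in(1,\infty)\setminus\{2\}$ and $\omega>\sup_\xi\operatorname{Re}\operatorname{spec}A(\xi)$. Then $A$ is well posed in $X_p$ if and only if it is well posed in $X_2$ and $P_\omega$ is nondegenerate.*

*For polynomial $A$ of fixed size and degree, and integer $s_j$, the well-posed systems form an effectively computable semialgebraic subset of the coefficient space.*

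In several important cases the criterion can be read off from the eigenvalues.

**Corollary 3.** *Let $A$ be well posed in $X_2$ and let $p\in(1,\infty)\setminus\{2\}$. If $A$ is well posed in $X_p$, there are $c_1,\dots,c_J\in\mathbb R^n$ and $C$ such that*
$$\min_j|\operatorname{Im}\lambda-c_j\cdot\xi|\le C(1+|\operatorname{Re}\lambda|)\qquad(\xi\in\mathbb R^n,\ \lambda\in\operatorname{spec}A(\xi)).\tag{T}$$
*Conversely, (T) implies well-posedness in $X_p$ in each of these cases:*

- *(a) $n=1$.*
- *(b) $n\ge2$ and the characteristic polynomial is radial in $\xi$. Here (T) is equivalent to $|\operatorname{Im}\lambda|\le C(1+|\operatorname{Re}\lambda|)$.*
- *(c) The real parts of the eigenvalues are bounded.*

There is also a discrete version. Scalar difference schemes in one dimension were characterized by Thomée [Th] in the maximum norm; see [BTW] for all $p\ne2$. In higher dimensions, [RS, ARV] give sufficient conditions for scalar schemes.

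**Theorem 4.** *Let $E(\xi)$ be a real-analytic, $2\pi\mathbb Z^n$-periodic $N\times N$ matrix, such as the amplification matrix of a difference scheme. The following are equivalent.*

1. *$E(D)$ is power bounded on $\ell^p(\mathbb Z^n;\mathbb C^N)$ for some $p\in(1,\infty)\setminus\{2\}$.*
2. *This holds for all $p\in(1,\infty)$.*
3. *This holds for $p=2$, and $\det(e^{i\tau}I-E(\xi))$ is locally nondegenerate.*

**Scope.** Corollary 2 also decides well-posedness for every system of classical symbols whose homogeneous terms are real-analytic on the sphere. Indeed, an analytic function $h$ on the sphere has a harmonic extension $\tilde h$ that is analytic near the closed ball. With $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$, the symbol $\langle\xi\rangle^\mu\tilde h(\xi/\langle\xi\rangle)$ lies in $\mathcal A$, has analytic homogeneous terms, and has principal part $|\xi|^\mu h(\xi/|\xi|)$. Subtracting finitely many such symbols leaves a bounded perturbation on $X_p$.

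We do not characterize the endpoints $p=1,\infty$, or symbols that are merely smooth on the sphere.

**Method.** Necessity rests on Fefferman's Kakeya argument [Fe], which Kenig and Tomas [KT] applied to rational multipliers; see also [dS]. We show that every degeneracy, in any codimension, can be rescaled to one planar obstruction. For sufficiency, the main step is that nondegeneracy produces the finite hyperplane arrangement in (H). The resolvent is then a Marcinkiewicz multiplier adapted to that arrangement.

## 2. Preliminaries

Write $\|m\|_{M_p}$ for the norm of the matrix multiplier $m(D)$ on vector-valued $L^p$, using the Euclidean norm on vectors. Throughout, $1<p<\infty$. We use these standard facts.

**(M1)** $M_p$ is a Banach algebra and $\|m\|_\infty=\|m\|_{M_2}\le\|m\|_{M_p}$. Its closed balls are closed under almost everywhere convergence.

**(M2)** If $m$ is continuous and $T$ is an affine map between Euclidean spaces, then $\|m\circ T\|_{M_p}\le\|m\|_{M_p}$ [dL]. This holds for matrices of any size: invertible $T$ is a change of variables and a modulation, and the general case follows by adding dummy variables and taking limits.

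**(M3)** For scalar $m$ and finitely many points $z_\nu$,
$$\|\operatorname{diag}(m(z_\nu+\cdot))\|_{M_p}\le\|m\|_{M_p}.$$
This is the Marcinkiewicz–Zygmund inequality combined with modulations, as in Meyer's lemma [Fe].

**(M4)** For $m\in C_c^\infty((\mathbb R\setminus0)^K)$, the Marcinkiewicz theorem [St, IV.6] gives
$$\|m\|_{M_p}\lesssim\max_{\alpha\in\{0,1\}^K}\|y^\alpha\partial^\alpha m\|_\infty.$$

**(M5)** A smooth periodic symbol has the same norm on $\ell^p(\mathbb Z^n)$ as on $L^p(\mathbb R^n)$. If $m$ is supported in a fixed cube, its periodization has norm $\lesssim\|m\|_{M_p}$ [dL, Jo].

We prove Theorems 1 and 4 together.

*Continuous case.* Put $\Lambda=\operatorname{diag}(\langle\xi\rangle^{s_j})$. Replacing $A$ by $\Lambda A\Lambda^{-1}-\omega I$, we may assume $X_p=L^p$ and $\omega=0$. Set
$$B(z)=i\tau I-A(\xi),\qquad\mathcal F=\mathcal A[\tau].$$

*Discrete case.* Set $B(z)=I-e^{-i\tau}E(\xi)$, and let $\mathcal F$ be the algebra of periodic real-analytic functions on $\mathbb R^d$. In this case all scalings have negative exponents, and "nondegenerate" means locally nondegenerate.

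In both cases define
$$F(\lambda,z)=\det(\lambda I+B(z)),\qquad P=F(0,\cdot),\qquad G_\sigma=\sigma(\sigma I+B)^{-1}.$$
Then $|P|$ is the modulus of the determinant in the relevant theorem.

Call the system *$p$-stable* if $\sup_{t\ge0}\|e^{tA}\|_{M_p}<\infty$, respectively $\sup_{k\ge0}\|E^k\|_{M_p}<\infty$. A $p$-stable system is $2$-stable, so the eigenvalues of $B(z)$ have nonnegative real parts. For $\sigma>0$,
$$G_\sigma=\sigma\int_0^\infty e^{-(\sigma+i\tau)t}e^{tA}\,dt,\quad\text{respectively}\quad G_\sigma=\sigma\sum_{k\ge0}\frac{e^{-ik\tau}E^k}{(1+\sigma)^{k+1}}.\tag{1}$$
Hence $p$-stability implies
$$\sup_{\sigma>0}\|G_\sigma\|_{M_p(\mathbb R^d)}<\infty.\tag{2}$$

Both theorems follow from three propositions. In the discrete case, (H) is required only for $z\in[-20,20]^d$.

**Proposition A.** *If $P$ is nondegenerate, it satisfies (H).*

**Proposition B.** *If the system is $p$-stable for some $p\ne2$, then $P$ is nondegenerate.*

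**Proposition C.** *If the system is $2$-stable and (H) holds, it is $p$-stable for all $1<p<\infty$.*

## 3. From nondegeneracy to hyperplanes

Choose affine coordinates $z=z_0+\sum_{j=1}^d y_jv_j$ and put $y_0=1$. Choose also a total order $\prec$ on $\{0,\dots,d\}$, with $0$ largest in the discrete case. The associated *cusps* are
$$U_\epsilon=\{y\in O:\ y_i<\epsilon y_j\text{ whenever }i\prec j\},\qquad0<\epsilon<1.$$
Let $u_1,\dots,u_d$ be the ratios $y_i/y_j$ of consecutive indices $i\prec j$. Each $y_j$ is a Laurent monomial in $u$. Each ratio $y_i/y_j$ with $i\prec j$ is a nonconstant ordinary monomial in $u$.

**Lemma 5.** *Let $0\ne f\in\mathcal F$. On a sufficiently small cusp,*
$$f=\sum_{\alpha\in\Sigma}c_\alpha(u)\,y^\alpha,\tag{3}$$
*where $\Sigma\subset\mathbb R^d$ is finite and nonempty, and the $c_\alpha$ are convergent power series with $c_\alpha(0)\ne0$.*

*Proof.* In the continuous case write $(\xi,1)=\sum_{j=0}^dy_j\theta_j$, and let $*$ be the $\prec$-largest index with $\theta_*\ne0$. Then $\theta_*\in\mathbb H$. If $h$ has degree $\mu$,
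$$h(\xi,1)=y_*^\mu\,h\Big(\theta_*+\sum_{j\prec*}\frac{y_j}{y_*}\theta_j\Big).$$
Thus $f$ is a finite sum $\sum_\nu u^{\beta_\nu}g_\nu(u)$ with $\beta_\nu\in\mathbb R^d$ and convergent power series $g_\nu$. In the discrete case this follows from the Taylor series at $z_0$.

After merging terms, the $\beta_\nu$ are distinct modulo $\mathbb Z^d$. By Dickson's lemma, the monomials occurring in $g_\nu$ have finitely many minimal elements under divisibility. Assign each monomial to one minimal monomial dividing it. This writes $g_\nu$ as a finite sum of distinct monomials times series with nonzero constant term, and gives (3). Finally, $\Sigma\ne\emptyset$ because $f$ is analytic and nonzero. ∎

Given a scaling, put $a_0=0$ and order the indices by the values of the $a_j$. With $\kappa=\max_{\alpha\in\Sigma}a\cdot\alpha$, Lemma 5 gives
$$r^{-\kappa}f(L_rx)\longrightarrow f_L(x):=\sum_{a\cdot\alpha=\kappa}c_\alpha(0)x^\alpha\qquad(x\in O).\tag{4}$$
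The *leading part* $f_L$ is analytic on $O$ and not identically zero. Therefore **$f$ is nondegenerate if and only if no leading part has a zero in $O$.**

The next lemma is a variant of the classical lower bound for polynomials that are nondegenerate on the faces of their Newton polyhedron [GV].

**Lemma 6.** *If $f$ is nondegenerate, then $|y_j\partial_{y_j}f|\lesssim|f|$ for $j=1,\dots,d$ on a sufficiently small cusp.*

*Proof.* By (3), $|y_j\partial_{y_j}f|\lesssim\sum_\Sigma y^\alpha$. So it suffices to prove $\sum_\Sigma y^\alpha\lesssim|f|$. Suppose instead that $|f|/\sum_\Sigma y^\alpha\to0$ along a sequence $y^{(k)}$ for which $u\to0$. Put $\eta_k=(\log y^{(k)}_j)_{j=1}^d$.

Let $\mathcal D$ consist of the differences of elements of $\Sigma$ and the vectors $e_i-e_j$, $0\le i,j\le d$, where $e_0=0$. Passing to a subsequence, assume that $\beta\cdot\eta_k$ converges in $[-\infty,\infty]$ for each $\beta\in\mathcal D$. Let $W$ be the span of those $\beta$ with finite limit. Write
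$$\eta_k=\eta_k'+\eta_k''\in W\oplus W^\perp.$$
Then $\eta_k'$ converges, say to $\log x$ with $x\in O$.

Take $a=\eta_{k_0}''$ with $k_0$ large. For $\beta\in\mathcal D$, the number $a\cdot\beta$ is negative, zero or positive according as the limit of $\beta\cdot\eta_k$ is $-\infty$, finite or $+\infty$. In particular, $a_i<a_j$ whenever $i\prec j$. So $a$ defines a scaling $L$ with the given order.

If $\alpha_0\in\Sigma$ maximizes $a\cdot\alpha$, then along our sequence
$$y^{-\alpha_0}\sum_\Sigma y^\alpha=O(1),\qquad y^{-\alpha_0}f\longrightarrow x^{-\alpha_0}f_L(x)\ne0.$$
This is a contradiction. ∎

**Proof of Proposition A.** For each affine coordinate system and each admissible order, fix a cusp on which Lemma 6 holds for $P$. We claim that finitely many of these cusps and finitely many hyperplanes cover $\mathbb R^d$, or the cube in the discrete case. This proves (H): let $\mathcal L$ consist of the coordinates of those cusps and the equations of those hyperplanes.

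If the claim fails, there is an ultrafilter on $\mathbb R^d$, or on the cube, containing the complement of every chosen cusp and of every hyperplane. Along it, every nonzero affine function has a definite sign, and each ratio of two such functions has a limit in $[-\infty,\infty]$.

We construct a basis $y_0=1,y_1,\dots,y_d$ of the affine functions such that $|y_i/y_j|$ tends to $0$ or $\infty$ whenever $i\ne j$. Given $y_0,\dots,y_{k-1}$, take $\ell$ outside their span. If $\ell/y_j$ tends to a finite $c\ne0$, replace $\ell$ by $\ell-cy_j=o(y_j)$. Each replacement strictly lowers the order of magnitude of $\ell$, so each $j$ is used at most once. The process therefore stops, and we take $y_k=\pm\ell$, positive along the ultrafilter.

Declare $i\prec j$ if $y_i/y_j\to0$. On the cube, the index $0$ is automatically largest. Every cusp for these coordinates and this order belongs to the ultrafilter, including the chosen one. This is a contradiction. ∎

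## 4. Necessity

**Lemma 7.** *Let $p\ne2$ and let $g:\mathbb R\to\mathbb C$ be bounded and continuous. Suppose that*
$$\big\|\operatorname{diag}\big(g(\zeta_2-u_\nu\zeta_1)\big)\big\|_{M_p(\mathbb R^2)}\le C$$
*for all finite families of real numbers $u_\nu$. Then $g$ is constant.*

*Proof.* By duality assume $p>2$. If $g$ is nonconstant, its inverse Fourier transform is not supported at $0$. Hence there are disjoint compact intervals $Y,Y'$ and $\varphi\in C_c^\infty(Y)$ with $|g(D)\varphi|\ge1$ on $Y'$.

For a bounded interval $I$, the multiplier $g(\zeta_2-u\zeta_1)$ acts by
$$1_I(x+uy)\varphi(y)\longmapsto1_I(x+uy)\,(g(D)\varphi)(y).$$
So every finite family of strips $S_\nu=\{x+u_\nu y\in I_\nu\}$ satisfies
$$\Big\|\sum1_{S_\nu}\Big\|_{L^{p/2}(\mathbb R\times Y')}\lesssim\Big\|\sum1_{S_\nu}\Big\|_{L^{p/2}(\mathbb R\times Y)}.\tag{5}$$
After an affine change of $y$, assume $Y'=[0,1]$ and $Y\subset[1+c,\infty)$ with $c>0$.

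We use Keich's form of the Besicovitch construction [Ke]. For $\varepsilon\in\{0,1\}^k$ put
$$X_\varepsilon(y)=\sum_{i=1}^k\varepsilon_i2^{-i}\Big(y-\frac ik\Big),\qquad S_\varepsilon=\{0\le x-X_\varepsilon(y)<c2^{-k}\}.$$
For $y\in Y$, the numbers $y-i/k$ decrease with $i$ and are at least $c$. If $\varepsilon$ and $\varepsilon'$ first differ at $j$, it follows that
$$|X_\varepsilon(y)-X_{\varepsilon'}(y)|\ge2^{-k}(y-j/k)\ge c2^{-k}.$$
The strips are thus disjoint over $Y$, and the norm on the right of (5) equals $(c|Y|)^{2/p}$.

For $(j-1)/k\le y\le j/k$, the terms with $i\ge j$ are nonpositive and have total size at most
$$\sum_{i\ge j}2^{-i}\frac{i-j+1}{k}=\frac{2^{2-j}}k.$$
The slice of $\bigcup S_\varepsilon$ at height $y$ is therefore covered by $2^{j-1}$ intervals of length $2^{2-j}/k+c2^{-k}$. So the union has area at most $(2+c)/k$ over $Y'$, whereas $\sum1_{S_\varepsilon}$ has integral $c$ there. By Hölder's inequality, the left side of (5) is $\gtrsim k^{1-2/p}$. This is a contradiction for large $k$. ∎

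**Proof of Proposition B.** Suppose $P_L(x^0)=0$ for a scaling $L$ and a point $x^0\in O$. Set
$$\gamma(s)=(e^{a_1s}x_1^0,\dots,e^{a_ds}x_d^0).$$
Since the $a_j$ are distinct and nonzero, $\gamma'(s),\dots,\gamma^{(d)}(s)$ form a basis for every $s$, by Vandermonde's determinant.

*Step 1: choose the scale of the spectral parameter.* Write $F(\lambda,z)=\sum_{j=0}^N\lambda^jf_j(z)$, so that $f_0=P$ and $f_N=1$. For $f_j\ne0$, let $\kappa_j$ and $Q_j$ be its exponent and leading part in (4). Then
$$Q_j(\gamma(s))=e^{\kappa_js}Q_j(x^0),\qquad Q_0(x^0)=0,\qquad Q_N=1.$$

The upper boundary of the convex hull of the points $(j,\kappa_j)$ runs from $j=0$ to $j=N$. It therefore has an edge with $Q_j(x^0)=0$ at the left endpoint and $Q_j(x^0)\ne0$ at the right endpoint. Let $J$ be the set of indices on this edge. Choose $b$ so that $\kappa_j+bj$ attains its maximum $\kappa$ exactly on $J$. Then
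$$r^{-\kappa}F(r^b\lambda,L_rx)\longrightarrow\Phi(\lambda,x):=\sum_{j\in J}\lambda^jQ_j(x).$$

For $x$ in a neighborhood $V$ of $x^0$, the polynomial $\Phi(\cdot,x)$ is nonzero. By Hurwitz's theorem it has no zeros in $\operatorname{Re}\lambda>0$. Choose $\chi\in C_c^\infty(V)$ equal to $1$ near $\gamma(\bar I)$, where $I$ is a small open interval around $0$. Since $\sigma\,\partial_\lambda F(\sigma,\cdot)/F(\sigma,\cdot)=\operatorname{tr}G_\sigma$, the functions
$$m_\lambda:=\chi\,\frac{\lambda\,\partial_\lambda\Phi}{\Phi}(\lambda,\cdot)=\lim_{r\to\infty}\chi\cdot(\operatorname{tr}G_{r^b\lambda})\circ L_r\qquad(\lambda>0)$$
are uniformly bounded in $M_p$, by (2), (M1) and (M2).

*Step 2: blow up along the curve.* For $j\in J$, let $k_j<\infty$ be the least order of vanishing of $Q_j$ at a point of $\gamma(I)$. Let $j_0$ be the least index in $J$ with $k_{j_0}=0$. By the choice of the edge, $j_0>\min J$. Put
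$$q=\min_{j\in J,\ j<j_0}\frac{k_j}{j_0-j}>0,\qquad\Psi_\delta(s,\lambda,\eta)=\delta^{-qj_0}\Phi(\delta^q\lambda,\gamma(s)+\delta\eta).$$
By Taylor's formula, as $\delta\to0$ these functions converge locally in $C^1$ to
$$\Psi(s,\lambda,\eta)=Q_{j_0}(\gamma(s))\lambda^{j_0}+\sum_{\substack{j\in J,\ j<j_0\\ k_j=q(j_0-j)}}\lambda^jR_j(s,\eta).\tag{6}$$
Here $R_j\not\equiv0$ is the Taylor term of degree $k_j\ge1$ in $\eta$. The sum is nonempty, so $\nabla_\eta\Psi\not\equiv0$. The leading coefficient never vanishes, so Hurwitz's theorem gives $\Psi\ne0$ for $\lambda>0$.

Letting $\delta\to0$ in the identity $\delta\,\partial_s\Psi_\delta=\gamma'(s)\cdot\nabla_\eta\Psi_\delta$ gives $\gamma'\cdot\nabla_\eta\Psi\equiv0$. Since $\gamma',\dots,\gamma^{(d)}$ span $\mathbb R^d$, some derivative $\theta=\gamma^{(k)}$ with $1\le k<d$ satisfies
$$\theta\cdot\nabla_\eta\Psi\equiv0,\qquad\theta'\cdot\nabla_\eta\Psi\not\equiv0.$$
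By (6), the function $(\theta'\cdot\nabla_\eta\Psi)/\Psi$ tends to $0$ as $\lambda\to\infty$. Its $\lambda$-derivative is therefore nonzero at some $(s_0,\lambda_0,\eta_0)$ with $\lambda_0>0$.

Define
$$\phi_s(\eta)=\frac{\lambda_0\,\partial_\lambda\Psi}{\Psi}(s,\lambda_0,\eta)=\lim_{\delta\to0}m_{\delta^q\lambda_0}(\gamma(s)+\delta\eta).$$
Each $\phi_s$ is invariant under translation along $\theta(s)$. The function
$$g(t)=\phi_{s_0}(\eta_0+t\theta'(s_0))$$
is smooth and bounded, and $g'(0)\ne0$ by equality of mixed derivatives.

*Step 3: reduce to the plane.* By (M1)–(M3), $\|\operatorname{diag}(\phi_{s_\nu})\|_{M_p}\le C$ for all finite families $s_\nu\in I$. Given real numbers $u_\nu$, take $s_\nu=s_0+hu_\nu$ with $h$ small. The invariance gives
$$\phi_{s_\nu}\Big(\eta_0+\frac{\zeta_1}h\theta(s_0)+\zeta_2\theta'(s_0)\Big)=\phi_{s_\nu}\Big(\eta_0+\zeta_1\frac{\theta(s_0)-\theta(s_\nu)}h+\zeta_2\theta'(s_0)\Big).$$
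The affine map on the left does not depend on $\nu$. As $h\to0$, the right side tends to $g(\zeta_2-u_\nu\zeta_1)$. By (M2) and (M1), $g$ satisfies the hypothesis of Lemma 7. This contradicts $g'(0)\ne0$. ∎

## 5. Sufficiency

Let $\mathcal L=\{\ell_1,\dots,\ell_K\}$ consist of nonzero affine functions whose linear parts span the dual of $\mathbb R^d$. Let $\Omega$ be the complement of their zero sets. For $z\in\Omega$ define the norm
$$|w|_z=\max_j\frac{|\partial_w\ell_j|}{|\ell_j(z)|}.$$
If $|w|_z\le1/2$, then $z+w\in\Omega$ and $|\cdot|_{z+w}\le2|\cdot|_z$.

Let $S(\mathcal L)$ be the class of smooth scalar or matrix functions on $\mathbb R^d$ such that
$$|\partial_w^km(z)|\le C_k|w|_z^k\qquad(z\in\Omega,\ w\in\mathbb R^d,\ k\ge0).$$
Polarization gives the corresponding bounds for mixed derivatives, and the class is closed under products. In the next two lemmas, all bounds depend only on $p,d,N,K$ and the constants $C_k$. They do not depend on the positions of the hyperplanes.

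**Lemma 8.** *If $m\in S(\mathcal L)$, then $\|m\|_{M_p}\lesssim1$.*

*Proof.* The affine map $T=(\ell_1,\dots,\ell_K):\mathbb R^d\to\mathbb R^K$ is injective. Using a fine grid in logarithmic coordinates, choose a smooth partition of unity $\{\psi_\nu\}$ on $(\mathbb R\setminus0)^K$ with compact supports and bounded overlap, such that $|y^\alpha\partial^\alpha\psi_\nu|\lesssim1$ and
$$\sum_j|y_j/y_j'-1|^2\le\tfrac14\qquad(y,y'\in\operatorname{supp}\psi_\nu).$$
Keep the indices for which the support contains a point $y^\nu=Tz^\nu$. Let $\pi_\nu$ be the nearest-point projection onto $T(\mathbb R^d)$ for the Euclidean norm $\|y\|_\nu=(\sum_j|y_j/y_j^\nu|^2)^{1/2}$. The affine map $R_\nu=T^{-1}\pi_\nu$ satisfies
$$R_\nu T=\mathrm{id},\qquad|R_\nu y-R_\nu y'|_{z^\nu}\le\|y-y'\|_\nu.$$
In particular, $|R_\nu y-z^\nu|_{z^\nu}\le1/2$ on $\operatorname{supp}\psi_\nu$.

By the chain rule, every finite sum $M=\sum_\nu\psi_\nu\cdot(m\circ R_\nu)$ satisfies $|y^\alpha\partial^\alpha M|\lesssim1$. Hence $\|M\circ T\|_{M_p}\lesssim1$ by (M4) and (M2). As the finite sums exhaust the indices, $M\circ T\to m$ on $\Omega$. Now apply (M1). ∎

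**Lemma 9.** *Let $\sigma>0$. If $g$ and $\sigma^2\partial_\tau^2g$ belong to $S(\mathcal L)$, then*
$$\Big\|\sigma\int_{\mathbb R}e^{i\tau/\sigma}\partial_\tau^2g(\tau,\cdot)\,d\tau\Big\|_{M_p(\mathbb R^n)}\lesssim1.$$

*Proof.* Write the hyperplanes $\{\ell_j=0\}$ with $\partial_\tau\ell_j\ne0$ as graphs $\tau=b_j(\xi)$. There is at least one. For these indices put
$$t_j=\frac{\tau-b_j(\xi)}\sigma,\qquad W=\sum_j\frac1{1+t_j^2}.$$
The unit vector $e_\tau$ in the $\tau$-direction satisfies $\sigma|e_\tau|_z=\max_j|t_j|^{-1}$. The two hypotheses therefore give
$$|\partial_w^k(\sigma^2\partial_\tau^2g)|\lesssim\min\big(1,\max_jt_j^{-2}\big)|w|_z^k\lesssim W|w|_z^k.$$
Also $|\partial_wt_j|\le|t_j|\,|w|_z$, so $|\partial_w^kW|\lesssim W|w|_z^k$. Thus $H=\sigma^2\partial_\tau^2g/W$ belongs to $S(\mathcal L)$.

The integral in the statement equals
$$\sum_je^{ib_j(\xi)/\sigma}\int_{\mathbb R}\frac{e^{it}}{1+t^2}\,H(b_j(\xi)+\sigma t,\xi)\,dt.$$
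The first factor is the symbol of a translation, up to a unimodular constant. Lemma 8 and (M2) bound the remaining integral in $M_p$. ∎

We also need a uniform Bernstein inequality. Its proof uses the Bautin ideal argument; compare [FY].

**Lemma 10.** *Let $\mathcal V\subset\mathcal F$ be a finite-dimensional subspace. There are constants $C_k$ such that*
$$|\partial_w^kf(z)|\le C_k\sup_{-1\le t\le1}|f(z+tw)|$$
*whenever $f\in\mathcal V$ and $|w_j|\le|z_j|$ for all $j$. In the discrete case we assume $z\in[-10,10]^d$.*

*Proof.* First let $\Theta(t,y)=\sum_ka_k(y)t^k$ be any function holomorphic near a point $(0,y_0)$. The ring of germs at $y_0$ is Noetherian, so finitely many coefficients $a_0,\dots,a_m$ generate the ideal of all the $a_k$. In the ring of germs at $(0,y_0)$, we then have $\Theta\in(a_0,\dots,a_m)+(t^k)$ for every $k$. Krull's intersection theorem gives $\Theta\in(a_0,\dots,a_m)$. So for some small $\rho\le1$ and all $y$ near $y_0$,
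$$\sup_{t\in\mathbb C,\ |t|<\rho}|\Theta(t,y)|\le C\max_{k\le m}|a_k(y)|.$$

Consider the holomorphic functions on this disc that are bounded by $C$ and satisfy $\max_{k\le m}|a_k|=1$. By Montel's theorem they form a compact family. None vanishes identically on the real interval $[-\rho/2,\rho/2]$. Together with Cauchy's estimates, this yields
$$|\partial_t^k\Theta(0,y)|\le C_k\sup_{-\rho/2\le t\le\rho/2}|\Theta(t,y)|$$
for $y$ near $y_0$. A finite covering makes the resulting inequality uniform on compact parameter sets.

In the discrete case, take as parameters $z$, $w$ and the normalized coefficients of $f$ in a basis of $\mathcal V$. In the continuous case, write $w=(w_0,w')$. Homogeneity gives
$$f(z+tw)=\sum_{j,\nu}c_{j\nu}\,t^j\,h_\nu(\theta+tv),\qquad\theta=\frac{(\xi,1)}{\langle\xi\rangle},\quad v=\frac{(w',0)}{\langle\xi\rangle},$$
where the finite index set and the $h_\nu$ depend only on $\mathcal V$. After normalizing $|c|=1$, the parameters $(c,\theta,v)$ lie in the compact set
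$$\{|c|=1\}\times(\mathbb H\cap S^n)\times\{|v|\le1\}.\qquad∎$$

**Proof of Proposition C.** Add the coordinate functions to the set $\mathcal L$ in (H), and put
$$\mathcal L_\sigma=\{\ell(\cdot+k\sigma e_\tau):\ \ell\in\mathcal L,\ 0\le k\le N\}.$$
Its cardinality is bounded independently of $\sigma$. From now on $\Omega$ and $|\cdot|_z$ refer to $\mathcal L_\sigma$, and all constants are independent of $\sigma$. In the discrete case we take $\sigma\le1/N$ and $z\in[-10,10]^d$.

*Step 1: the determinant varies slowly.* Let $z\in\Omega$ and $|w|_z\le1/2$. Applying (H) and Gronwall's inequality along segments gives
$$|P(z+w+k\sigma e_\tau)|\lesssim|P(z+k\sigma e_\tau)|\qquad(0\le k\le N).$$
In the discrete case these segments stay in $[-20,20]^d$.

At every point $z$ we have $|P(z+k\sigma e_\tau)|=|F(\sigma\zeta_k,z)|$, where $\zeta_k=ik$ in the continuous case and $\zeta_k=(e^{ik\sigma}-1)/\sigma$ in the discrete case. These $N+1$ nodes are uniformly bounded and uniformly separated. We claim that
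$$|F(\sigma,z)|\asymp\sum_{k=0}^N|P(z+k\sigma e_\tau)|.$$
The upper bound for $|F(\sigma,z)|$ is Lagrange interpolation. The lower bound follows by factoring $F$ and using $|\sigma\zeta+\mu|\le(1+|\zeta|)|\sigma+\mu|$ for $\operatorname{Re}\mu\ge0$. Consequently,
$$|F(\sigma,z+w)|\lesssim|F(\sigma,z)|\qquad(|w|_z\le1/2).\tag{7}$$

*Step 2: the resolvent is a symbol.* Put
$$Z_\sigma=\sigma\operatorname{adj}(\sigma I+B)=F(\sigma,\cdot)\,G_\sigma.$$
By $2$-stability, $G_\sigma$ is uniformly bounded. So (7) also gives $|Z_\sigma(z+w)|\lesssim|F(\sigma,z)|$. The function $F(\sigma,\cdot)$ and the entries of $Z_\sigma$ lie in a fixed finite-dimensional subspace of $\mathcal F$. Lemma 10 gives
$$|\partial_w^kF(\sigma,z)|+|\partial_w^kZ_\sigma(z)|\lesssim|F(\sigma,z)|\,|w|_z^k.$$
By the quotient rule, $G_\sigma$ satisfies the estimates of $S(\mathcal L_\sigma)$ uniformly.

*Step 3: the continuous case.* We have $\sigma^2\partial_\tau^2G_\sigma=-2G_\sigma^3$, so Lemma 9 applies to $g=G_\sigma$. Fourier inversion in (1) gives
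$$\sigma\int e^{i\tau/\sigma}\partial_\tau^2G_\sigma\,d\tau=-\frac{2\pi}{e}\,e^{A/\sigma}.$$
Taking $\sigma=1/t$ proves $p$-stability.

*Step 4: the discrete case.* Choose $\chi_0\in C_c^\infty(-10,10)$ whose $2\pi$-translates sum to $1$. Put
$$\chi(\xi)=\prod_j\chi_0(\xi_j),\qquad g=\chi_0(\tau)\chi(\xi)G_\sigma.$$
On the cube we have $|w|\lesssim|w|_z$, so every fixed smooth function satisfies the symbol estimates there. Since $\sigma\partial_\tau G_\sigma=-G_\sigma(\partial_\tau B)G_\sigma$, Lemma 9 applies to $g$. For $\sigma=1/k$ with $k\ge N$, formula (1) gives
$$\sigma\int e^{i\tau/\sigma}\partial_\tau^2g\,d\tau=-2\pi(1+1/k)^{-k-1}\chi E^k.$$
The periodization of $\chi E^k$ is $E^k$, so (M5) proves $p$-stability. ∎

This completes the proofs of Theorems 1 and 4.

## 6. Corollaries and examples

Real affine functions are nondegenerate, because the exponents $0,a_1,\dots,a_d$ are distinct. Nondegeneracy is preserved by products, by sums and positive powers of absolute values, and by passing to a function of comparable modulus.

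Let $\lambda_k(\xi)$ be the eigenvalues of $A(\xi)$, and let $\omega>\sup\operatorname{Re}\lambda_k$. Put $\rho_k=\omega-\operatorname{Re}\lambda_k\asymp1+|\operatorname{Re}\lambda_k|$. Then
$$|P_\omega|\asymp\prod_k\big(\rho_k+|\tau-\operatorname{Im}\lambda_k|\big).\tag{8}$$

**Proof of Corollary 2.** Well-posedness is equivalent to $(S_p)$ for large $\omega$. By (8), nondegeneracy of $P_\omega$ does not depend on the choice of $\omega>\sup\operatorname{Re}\lambda_k$. Theorem 1 gives the first assertion.

For polynomial $A$ and integer $s_j$, Kreiss's condition for $\Lambda A\Lambda^{-1}-\omega I$ is a first-order formula over the real field. So is nondegeneracy, because the monomials in a leading part are selected by finitely many coefficient conditions and linear inequalities in $a$. The second assertion follows from Tarski–Seidenberg quantifier elimination. ∎

**Proof of Corollary 3.** Suppose $A$ is well posed in $X_p$, and take $\omega$ large. Applying (H) with $w=e_\tau$ gives affine functions $b_j$ such that
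$$|\partial_\tau P_\omega/P_\omega|\,\min_j|\tau-b_j(\xi)|\le C,$$
and this holds everywhere by continuity. Every term of
$$-i\,\partial_\tau P_\omega/P_\omega=\sum_k(\omega+i\tau-\lambda_k)^{-1}$$
has positive real part. At $\tau=\operatorname{Im}\lambda_k$, the sum therefore has modulus at least $1/\rho_k$. This proves (T).

Conversely, (T) allows us to replace $\operatorname{Im}\lambda_k$ in (8) by $c_{j(k,\xi)}\cdot\xi$, where $j(k,\xi)$ is the least index attaining the minimum in (T).

(a) Order the eigenvalues lexicographically. They are then definable in the real field with restricted analytic functions and real powers. By Miller's theorem [Mi], this structure is o-minimal, and its positive functions of one variable are asymptotic at infinity to constant multiples of powers. (For polynomial $A$, Puiseux's theorem suffices.) Hence $j(k,\xi)$ is eventually constant on each half-line, and
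$$|P_\omega|\asymp\prod_k\big(\langle\xi\rangle^{m_k^\pm}+|\tau-c_k^\pm\xi|\big)\qquad(\pm\xi\ge0),$$
with $m_k^\pm\ge0$. Both products are nondegenerate. Along a scaling, the eventual sign of $\xi$ does not depend on $x\in O$. So $P_\omega$ is nondegenerate.

(b) Fix an eigenvalue $\lambda$ on the sphere $|\xi|=R$. For some $j$, the inequality in (T) holds on at least a fraction $1/J$ of that sphere. Since $n\ge2$, the oscillation of $c_j\cdot\xi$ on such a set is $\gtrsim|c_j|R$. Thus $|c_j|R\lesssim1+|\operatorname{Re}\lambda|$, and so $|\operatorname{Im}\lambda|\lesssim1+|\operatorname{Re}\lambda|$. The argument of (a), applied in the radial variable, now gives
$$|P_\omega|\asymp\prod_k(\langle\xi\rangle^{m_k}+|\tau|),$$
which is nondegenerate.

(c) Fix a scaling and $x,x'\in O$. On the image of the segment $[x,x']$, each $|(c_i-c_j)\cdot\xi|$ is either uniformly bounded or tends uniformly to infinity. For large $r$, the eigenvalues therefore form separated clusters, each within bounded distance of some $ic_j\cdot\xi$. By continuity, the number of eigenvalues in each cluster is constant along the segment. Each factor $1+|\tau-c_j\cdot\xi|$ is nondegenerate, so (8) gives $|P_\omega(L_rx)|\asymp|P_\omega(L_rx')|$. ∎

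**Example 1: the thermoelastic plate.** With Fourier's law and inertial parameter $\mu>0$, the system is well posed for $p=2$. Its characteristic polynomial is radial, and its eigenvalues are $-|\xi|^2+O(1)$ and $\pm i\mu^{-1/2}|\xi|+O(1)$ [DH, §4]. Corollary 3 recovers the result of [DH] that it is well posed for $p\ne2$ exactly when $n=1$.

**Example 2: damping in some directions.** For $0\le k\le n$, consider
$$u_{tt}-\Delta u-\sum_{j\le k}\partial_j^2u_t=0\qquad\text{in }H^1_p\times L^p.$$
*For $p\ne2$ this is well posed if and only if $k\ge n-1$.*

The energy estimate gives well-posedness for $p=2$. Put $q=\sum_{j\le k}\xi_j^2$ and $\zeta^2=\sum_{j>k}\xi_j^2$. Then
$$P_1=(1+i\tau)^2+\zeta^2+q(2+i\tau).$$
The quotient
$$\frac{(1+i\tau)^2+\zeta^2}{2+i\tau}=i\tau+\frac{1+\zeta^2}{2+i\tau}$$
has positive real part. Hence
$$|P_1|\asymp q(1+|\tau|)+(1+|\tau-\zeta|)(1+|\tau+\zeta|).$$
If $k\ge n-1$, we may take $\zeta=\xi_n$ or $\zeta=0$, and $P_1$ is nondegenerate. If $k\le n-2$, set
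$$\tau-\xi_n=rx_1,\qquad\xi_{n-1}=r^2x_2,\qquad\tau+\xi_n=r^3x_3,$$
and give the other variables distinct negative exponents. The leading part is $x_2^2-x_1x_3$, which vanishes in $O$.

**Example 3: (T) is not sufficient in general.** On $\mathbb R^2$, the scalar symbols
$$-\xi_1^2\xi_2^2\qquad\text{and}\qquad-(\xi_2-\xi_1^2)^2-\xi_1^2$$
are both real and nonpositive. The first is well posed for all $1<p<\infty$, because $|P_1|\asymp1+|\tau|+\xi_1^2\xi_2^2$. The second is ill posed for every $p\ne2$, because the scaling $(\xi_1,\xi_2,\tau)=(rx_1,r^2x_2,r^3x_3)$ gives the leading part $(x_2-x_1^2)^2$.
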